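\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\s}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}\newcommand{\fn}{\mathfrak n}\newcommand{\fh}{\mathfrak h}
\newcommand{\cP}{\mathcal P}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\Wl}{W_{\rm loc}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Smooth rigidity without hyperbolicity or commutativity]{Smooth rigidity of affine actions without hyperbolicity or commutativity}
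\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every topological conjugacy between a $C^\infty$ action of an arbitrary group and an affine action on an infranilmanifold without rank-one factors is a $C^\infty$ diffeomorphism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $X=G/\Lambda$ be a compact nilmanifold. A diffeomorphism $T$ of $X$ is {\bf affine} if $T(gx)=A(g)T(x)$ for an automorphism $A$ of $G$, called its linear part. We consider an action $\rho$ of a group $\Gamma$ by affine maps $\rho^\gamma$, with linear parts $A^\gamma$.

\begin{definition}
The action $\rho$ has a {\bf rank-one factor} if a finite index subgroup of $\Gamma$ acts through a cyclic group, possibly trivial, on a nonzero invariant subspace of $H^1(X;\Q)$. An affine action on an infranilmanifold has a rank-one factor if the group of all its lifts to the canonical nilmanifold cover has one.
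\end{definition}

Such subspaces are dual to toral factors of $X$. For $\Gamma=\Z^r$ this is the usual notion; see \cite[Lemma 2.9]{RHW}.

\begin{theorem}\label{Main}
Let $\Gamma$ be any group, and let $\rho$ be an affine action of $\Gamma$ on a compact infranilmanifold $X$ with no rank-one factor. Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on a manifold $M$. Then every homeomorphism $\phi:X\to M$ with $\phi\circ\rho^\gamma=\alpha^\gamma\circ\phi$ for all $\gamma\in\Gamma$ is a $C^\infty$ diffeomorphism.
\end{theorem}

In other words, $\rho$ preserves exactly one smooth structure. No modulus of continuity is assumed for $\phi$. Neither action needs to contain a hyperbolic element, and the linear part may be reducible, non-semisimple, or have neutral directions common to all elements. The assumption on factors cannot be dropped. If $\rho$ is a product and one factor is generated by a hyperbolic toral automorphism, a generic small perturbation of that automorphism gives an action which is topologically but not smoothly conjugate to $\rho$.

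For $\Gamma=\Z^r$ the following consequence is the global rigidity theorem of Rodriguez Hertz and Wang \cite[Theorem 1.1]{RHW}.

\begin{corollary}\label{Anosov}
Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on a manifold homeomorphic to a compact infranilmanifold. Suppose that $\alpha^{\gamma_0}$ is Anosov and that $\langle\gamma_0\rangle$ is subnormal in $\Gamma$, as is automatic for nilpotent $\Gamma$. Then $\alpha$ is topologically conjugate to an affine action. If that action has no rank-one factor, the conjugacy is a $C^\infty$ diffeomorphism.
\end{corollary}

The first half of the proof does not use that $\phi$ is invertible. Let $G^s_\gamma\subset G$ be the stable subgroup of $A^\gamma$, and let $U$ be the group generated by all the $G^s_\gamma$.

\begin{theorem}\label{Maps}
Let $\rho$ be an affine action on a compact nilmanifold $X$ with no rank-one factor, and let $\alpha$ be a $C^\infty$ action of the same group on any closed manifold $M$. Every continuous equivariant map $\phi:X\to M$ is uniformly $C^\infty$ along the orbits of $U$. In particular $\phi$ is $C^\infty$ if $U=G$, for instance if some $\rho^\gamma$ is hyperbolic.
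\end{theorem}

\subsection{Background of the problem}
Katok and Spatzier \cite{KS97} proved local rigidity for higher rank abelian algebraic Anosov actions. Their global rigidity conjecture was established on infranilmanifolds in \cite{RHW}, following \cite{RH07} and \cite{FKS}. Brown, Rodriguez Hertz and Wang \cite{BRHW} used this to treat Anosov actions of higher rank lattices. See \cite{Sp} for a recent survey. In these works the Anosov element supplies a bi-H\"older conjugacy and uniformly hyperbolic foliations. Commutativity then supplies Weyl chamber walls, along which a cohomological equation is solved by exponential mixing.

Without an Anosov element, there is the local rigidity theorem of Damjanovi\'c and Katok \cite{DK} on tori, and Sandfeldt's global theorem \cite{Sa} for certain partially hyperbolic actions with one-dimensional center. For a single toral automorphism satisfying an irreducibility condition, Kalinin, Sadovskaya and Wang \cite{KSW} upgrade $C^{1+\text{H\"older}}$ conjugacies to $C^\infty$ ones, allowing neutral directions. Without commutativity, the closest results are Cawley's \cite{C} for $\mathrm{SL}(2,\Z)$ and that of Gorodnik, Hitchman and Spatzier \cite{GHS}. The latter proves smoothness of topological conjugacies for $C^1$-small perturbations of certain irreducible affine actions of Zariski dense groups.

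Theorem \ref{Main} is global and needs none of these additional hypotheses. It reduces the Katok--Spatzier conjecture for $\Z^r$-actions to finding a topological conjugacy with an affine model without rank-one factors. It does not produce that conjugacy on a general manifold. The proof also uses derivatives of all orders, and we make no claim in finite smoothness.

\subsection{Organization of paper}
Section \ref{Prelim} contains reductions and two interpolation estimates. Theorem \ref{Maps} is proved in Section \ref{Stable}. A Weyl chamber wall is replaced there by a pair of long random words which scale a stable direction by the same factor. The absence of rank-one factors makes such pairs mixing, through a heat kernel bound proved in Appendix \ref{Heat}. Comparing the two words shows that the graph of $\phi$ along that direction is homogeneous.

This scheme is indebted to the use of leafwise measures in \cite{KS96,KK} and to the comparison of random trajectories in \cite{BQ,BRH}. Lemma \ref{Poly} is a version of the nonstationary normal forms of \cite{KSa,Me}. Lemma \ref{Interp} is in the spirit of Yomdin's estimates \cite{Y}.

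Section \ref{PH} shows that a conjugacy is an immersion along $U$, so that each $\alpha^\gamma$ is partially hyperbolic with subexponential center. Section \ref{Conc} obtains the remaining directions by counting returns of $U$-orbits.

\section{Preliminaries}\label{Prelim}

\subsection{General settings}
The canonical cover of an infranilmanifold is characteristic, so both actions and the conjugacy lift to it. We therefore take $X=G/\Lambda$, with dimension $d$ and Haar measure $m_X$. We fix a right invariant metric on $G$ and write $|g|$ for the distance to the identity. We embed $M$ in $\R^D$ and extend each $\alpha^\gamma$ to a compactly supported smooth map of $\R^D$. Constants $C,c>0$ may change from line to line.

\begin{lemma}\label{Reduce}
Every $\gamma\in\Gamma$ has a positive power in a finitely generated subgroup which has no rank-one factor and has Zariski connected linear part.
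\end{lemma}
\begin{proof}
Let $\mathbf H$ be the identity component of the Zariski closure of $\Gamma$ acting on $H^1(X;\Q)$. Choose a finitely generated subgroup whose closure has maximal dimension. The identity component of this closure is normalized by $\Gamma$. Modulo it, $\Gamma$ becomes a torsion subgroup of some $\GL(n,\Q)$, which is finite. So this component is $\mathbf H$.

A rank-one factor of any larger subgroup gives an irreducible $\mathbf H$-submodule on which $\mathbf H$ is abelian. There are finitely many such modules up to isomorphism. On each of them $\Gamma\cap\mathbf H$ acts as an abelian group of integer matrices, which is finitely generated and not virtually cyclic. Add generators of these groups, add $\gamma$, and pass to a finite index subgroup.
\end{proof}

It suffices to prove both theorems for such subgroups. From now on $\Gamma$ is finitely generated, its linear part is Zariski connected, $\rho$ has no rank-one factor, and $\phi:X\to M$ is continuous and equivariant.

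\subsection{Smooth directions}
Let $\s$ be the set of $v\in\g$ for which all the derivatives $\partial_v^k\phi$ exist and are continuous on $X$. By equivariance $\s$ is $\Gamma$-invariant. We say that $\phi$ is {\bf uniformly smooth} along a Lie subgroup $H$ if $h\mapsto\phi(hx)$ is $C^\infty$ on $H$ and depends continuously on $x$ in the $C^\infty$ topology.

\begin{lemma}\label{Subalg}
The set $\s$ is a subalgebra, and $\phi$ is uniformly smooth along $\exp\s$.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_k\in\s$ generate the Lie algebra of a subgroup $H$. By \cite[Theorem 2.1]{KS94}, a function on $H$ with continuous derivatives of all orders along each of the right invariant fields $v_i$ is $C^\infty$. By the closed graph theorem these derivatives define the $C^\infty$ topology. Hence $\phi$ is uniformly smooth along $H$.
\end{proof}

In the next lemma $B_j$ are the unit balls of Euclidean spaces of a fixed dimension, and $A_j:B_j\to B_{j+1}$ are linear maps of norm at most $\vartheta<1$. The maps $\psi_j$ are smooth on $B_j$, and $m_j=\|D^k\psi_j\|_{C^0}$.

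\begin{lemma}\label{Interp}
Suppose $\vartheta^kL\le1/4$.
\begin{enumerate}
\item Let $F_j$ range over a finite set of compactly supported smooth maps with $\|DF_j\|\le L$. There are $\delta,C$ such that, if $\psi_j=F_j\circ\psi_{j+1}\circ A_j$ and $\psi_{j+1}$ has oscillation at most $\delta$, then $m_j\le\frac12m_{j+1}+C$.
\item Let $\Phi_j$ be matrix functions, bounded in $C^k$, with $\|\Phi_j\|_{C^0}\le L$. There are $\delta,C$ such that, if $\psi_j=\Phi_j\cdot(\psi_{j+1}\circ A_j)$ and $|\psi_j|\le\mu_j$ on a $\delta$-dense subset of $B_j$, then
\[m_j\le\tfrac12m_{j+1}+C\mu_{j+1},\qquad\|\psi_j\|_{C^k}\le C(m_j+\mu_j).\]
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the term containing $D^k\psi_{j+1}$ is at most $m_{j+1}/4$. In (1), interpolation gives $\|D^i\psi_{j+1}\|\le C\delta^{1-i/k}(1+m_{j+1})^{i/k}$ for $1\le i\le k$. Every other term in the chain rule has at least two such factors, of total order $k$, so it is at most $C\delta(1+m_{j+1})$. In (2), combine $\|\psi\|_{C^{k-1}}\le\eps\|D^k\psi\|+C_\eps\|\psi\|_{C^0}$ with $\|\psi\|_{C^0}\le\mu+\delta\|D\psi\|$, choosing first $\eps$ and then $\delta$.
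\end{proof}

\subsection{Equidistribution}
We use the following case of \cite[Theorem 2.9]{GT}. If $(g^nx)_{n\le N}$ is not $\delta$-equidistributed in a fixed nilmanifold, as tested on Lipschitz functions, then there is a nonzero horizontal character $\chi$ with $|\chi|\le C\delta^{-C}$ and $\|\chi(g)\|_{\R/\Z}\le C\delta^{-C}/N$. Horizontal characters of $X$ are identified with $H^1(X;\Z)$.

Call a sequence of affine maps $T_j$ {\bf mixing} if every finite set $\Xi\subset H^1(X;\Z)\setminus\{0\}$ satisfies $T_j^*\Xi\cap\Xi=\emptyset$ for large $j$. This property is unchanged by composition with translations.

\begin{lemma}\label{Mix}
If $T_j$ is mixing, then $(\mathrm{id}\times T_j)_*m_X\to m_X\times m_X$.
\end{lemma}
\begin{proof}
Up to bounded translations the $T_j$ are automorphisms. If $g$ is an ergodic translation of $X$, the orbit of $(g,T_jg)$ equidistributes on the graph of $T_j$. Suppose the graph measure stays away from the product. Letting $N\to\infty$ above gives a nonzero pair $(\chi',\chi)$ of bounded size with $\chi'+T_j^*\chi=0$, a contradiction.
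\end{proof}

Let $\fu$ be the Lie algebra of $U$, and let $U_R$ be the ball of radius $R\ge2$ for the intrinsic metric of $U$.

\begin{lemma}\label{GroupU}
The group $U$ is normal. Every element of $U_R$ is a product of boundedly many elements of size at most $R^C$, taken from a fixed finite list of groups $G^s_\gamma$. For every $x$, the set $U_Rx$ is $CR^{-c}$-dense in $X$.
\end{lemma}
\begin{proof}
The stable and unstable subalgebras of $A^\gamma$ are normalized by the neutral one, so they generate an ideal. Thus $U$ is normal. Finitely many $G^s_\gamma$ generate $U$, and the second claim follows by taking commutators along its lower central series.

The classes in $H^1(X;\Q)$ which annihilate $\fu$ form an invariant subspace, on which all eigenvalues have modulus one and hence are roots of unity. A finite index subgroup acts unipotently there, and has a fixed vector unless the subspace is zero. So the subspace is zero. The image of $\fu$ in $\g/[\g,\g]$ is defined over a real number field. It therefore contains a vector whose coordinates are algebraic and, together with $1$, linearly independent over $\Q$. Apply Liouville's inequality and \cite{GT} to a lift of this vector.
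\end{proof}

\section{Smoothness along stable subgroups}\label{Stable}

\subsection{The random walk}
Fix a finite symmetric generating set $S$ containing the identity, and a probability measure $\theta$ with support $S$. Let $\mathrm{Fl}$ be the compact space of complete flags $\cF$ in $\g$ with $[\g,\cF_j]\subset\cF_{j-1}$. On $B=S^\Z\times\mathrm{Fl}$ put
\[\sigma(\omega,\cF)=\big((\omega_{n+1})_n,A^{\omega_0}\cF\big).\]
An ergodic stationary measure for the chain $\cF\mapsto(A^\gamma)^{-1}\cF$ gives an ergodic $\sigma$-invariant measure $\beta$. Under $\beta$ the past $(\omega_n)_{n<0}$ of a point $b=(\omega,\cF)$ is i.i.d.\ with law $\theta$, and is independent of $b^+=((\omega_n)_{n\ge0},\cF)$.

Let $Z=B\times X$, with the measure $\beta\times m_X$ and the map $T(b,x)=(\sigma b,\rho^{\omega_0}x)$. For $z=(b,x)$ write $gz=(b,gx)$ and $\phi(z)=\phi(x)$. Write $A^n=A^n_b$ and $f^n=f^n_b$ for the maps $A^\gamma$ and $\alpha^\gamma$ with $\gamma=\omega_{n-1}\cdots\omega_0$. Let $\g^s_b$ be the subalgebra of vectors which $A^n$ contracts exponentially.

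\begin{proposition}\label{Step}
Let $\fn_b=\cF_{j-1}\cap\g^s_b$ and $\fv_b=\cF_j\cap\g^s_b$. If $\fn_b\subset\s$ almost surely, then $\fv_b\subset\s$ almost surely.
\end{proposition}

The proof occupies most of this section. We may assume $\dim\fv_b/\fn_b=1$. Let $N_b\lhd V_b$ be the corresponding groups. Choose a unit vector $e_b\in\fv_b$ orthogonal to $\fn_b$, as a measurable function of $b^+$. Let $t_b:V_b\to\R$ be the homomorphism with kernel $N_b$ and $t_b(\exp e_b)=1$. Then $t_{\sigma b}\circ A_b=a(b)t_b$, where $\log|a|$ is bounded and has mean $-\lambda<0$.

\subsection{Mixing pairs}
The map $\hat\sigma(b,r)=(\sigma b,a(b)r)$ of $B\times\R^*$ preserves $\beta\times dr/|r|$. We say that $(b',r')$ and $(b'',r'')$ are {\bf linked by} $g\in\Gamma$ if, for some $n',n''$, the points $\hat\sigma^{n'}(b',r')$ and $\hat\sigma^{n''}(b'',r'')$ have the same coordinates $(b^+,r)$, and
\[g=(\omega''_{n''-1}\cdots\omega''_0)^{-1}\,\omega'_{n'-1}\cdots\omega'_0.\]
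In that case $A^g$ maps $V_{b'}$ to $V_{b''}$, maps $N_{b'}$ to $N_{b''}$, and carries $t_{b'}/r'$ to $t_{b''}/r''$.

\begin{lemma}\label{Pairs}
Every set $K\subset B\times\R^*$ of positive measure contains a sequence of pairs linked by elements $g_j$ for which $\rho^{g_j}$ is mixing.
\end{lemma}
\begin{proof}
Fix a finite set $\Xi$ of nonzero characters. Shrink $K$ so that $\log|r|$ is bounded on it and the Birkhoff averages of $\log|a|$ converge uniformly on it. Then $\log|r|=-\lambda n+o(n)$ on $\hat\sigma^nK$. The sets $\hat\sigma^nK$, $l\le n\le2l$, have the same measure and lie in the region $|\log|r||\le Cl$. Hence for some value of $(b^+,r)$ their conditional probabilities have sum at least $c$, with $c$ independent of $l$. Only $o(l)$ values of $n$ contribute to this sum.

So there is $n\ge l$ for which the set $E$ of products $\omega_{-1}\cdots\omega_{-n}$ arising from points of $\hat\sigma^nK$ with this $(b^+,r)$ satisfies $\theta^{*n}(E)\ge c/o(l)$. Fix $\gamma''\in E$. By Theorem \ref{HeatThm}, the set of $\gamma$ with $\gamma\Xi\cap\gamma''\Xi\ne\emptyset$ has $\theta^{*n}$-measure at most $C_\Xi/n$. For large $l$ some $\gamma'\in E$ lies outside this set. Then $g=(\gamma'')^{-1}\gamma'$ links two points of $K$, and $g\Xi\cap\Xi=\emptyset$.
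\end{proof}

It follows that $T$ is ergodic. Indeed, the $\sigma$-algebra of $(b^+,x)$ is decreasing and generating, so an invariant $L^2$ function $F$ depends only on $(b^+,x)$. Hence $F(b',\cdot)=F(b'',\cdot)\circ\rho^g$ for linked pairs in a conull set. Take $K$ compact, with $b\mapsto F(b,\cdot)\in L^2(X)$ continuous on it and the variance of $F(b,\cdot)$ bounded below. Lemmas \ref{Pairs} and \ref{Mix} show that no such $K$ has positive measure. So $F$ is independent of $x$, and hence constant.

\subsection{Polynomials on stable manifolds}
For $y\in M$ put $d_n(y)=d(f^ny,f^n\phi(z))$. Let $W^s(z)$ be the set of $y$ for which $d_n(y)\to0$ exponentially. Fix $\kappa>0$ such that all negative exponents of $A^n$, and of $Df^n$ along $\phi$, are less than $-\kappa$. The stable manifold theorem \cite{Ru} provides closed $C^\infty$ discs $\Wl(z)$ centered at $\phi(z)$ and a function $\ell\ge2$, with $\log\ell(T^nz)=o(n)$ almost surely, such that:
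\begin{itemize}
\item $d_n(y)\le\ell(z)e^{-\kappa n}d_0(y)$ on $\Wl(z)$;
\item $y\in W^s(z)$ if and only if $f^ny\in\Wl(T^nz)$ for all large $n$;
\item if $fy\in\Wl(Tz)$ and $d_0(y)\le1/\ell(z)$, then $y\in\Wl(z)$.
\end{itemize}

\begin{lemma}\label{Poly}
For $z$ in a conull set there is a finite-dimensional space $\cP_z$ of functions on $W^s(z)$, containing the constants, with the following properties.
\begin{enumerate}
\item It depends only on $(\omega_n)_{n\ge0}$ and on the set $W^s(z)$, and $\cP_z=\cP_{Tz}\circ f$. It has a measurable norm $|\cdot|_z$ which $T$ changes by a bounded factor.
\item Its elements are smooth on $\Wl(z)$ and include local coordinates at $\phi(z)$. They are bounded and continuous on every set on which $\sup_ne^{\kappa n}d_n$ is bounded.
\item Put $|y|_z=\sup_{|p|_z\le1}|p(y)-p(\phi(z))|$. If $y\in W^s(z)$, $|y|_z\le e^m$ and $m\ge m_0(z)$, then $f^ny\in\Wl(T^nz)$ and $d_n(y)\le e^{-\kappa n/4}$ for all $n\ge8m/\kappa$.
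\item If $\phi(vz)\in W^s(z)$ with $v\in V_b$, then $\phi(N_bvz)\subset W^s(z)$. For $p\in\cP_z$ the function $w\mapsto p(\phi(wvz))$ is a polynomial of bounded degree on $N_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L>0$ exceed the logarithms of the Lipschitz constants of $\alpha^\gamma$, $\gamma\in S$. For a $k$-jet $q$ of a function at $\phi(z)$, let $q_n$ be the $k$-jet of $q\circ(f^n)^{-1}$. We regard it as a polynomial in exponential coordinates. Let $J^k_z$ be the Oseledets subspace on which $\limsup\frac1n\log\|q_n\|\le L$. Truncation maps $J_z^{k'}$ onto $J^k_z$ for $k'\ge k$, and $J_z^1$ contains all $1$-jets. Fix $k$ with $k\kappa>L$. For $y\in W^s(z)$ and large $n$,
\[|q_{n+1}(f^{n+1}y)-q_n(f^ny)|\le C\|q_n\|\,d_n(y)^{k+1}.\]
So $p_q(y)=\lim q_n(f^ny)$ exists for $q\in J^k_z$. Let $\cP_z=\{p_q\}$, with the quotient norm. Lifting $q$ to $J^{k'}_z$ does not change $p_q$.

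The convergence is uniform on the sets described in (2). The derivatives of $f^n$ grow at most exponentially, so by taking $k'$ large we obtain convergence in any given $C^i$ norm on $\Wl(z)$. Moreover $p_q$ and $q$ have the same $1$-jet along $\Wl(z)$ at $\phi(z)$. This proves (2).

For (1), only the change of base point needs proof. Let $\tilde z$ have the same future as $z$, with $\phi(\tilde z)\in W^s(z)$. Take $q\in J^{k'}_z$, and let $\tilde q_n$ be the $k$-jet of the polynomial $q_n$ at $f^n\phi(\tilde z)$. The $\tilde q_n$ form a pseudo-orbit of the $k$-jet cocycle, with errors $O(\|q_n\|e^{-(k'-k)\kappa n})$. For large $k'$ these errors are summable after multiplication by the norms of the inverse cocycle. Hence there is a true orbit $\hat q_n$ with $\|\hat q_n-\tilde q_n\|\to0$. Then $\hat q_0\in J^k_{\tilde z}$ and $p_{\hat q_0}=p_q$.

For (3), enlarge $\ell$ to dominate the constants in Oseledets' theorem. On $\Wl(z)$ we then have $|p_q(y)-q(y)|\le\ell^C\|q\|d_0(y)^2$, and every unit covector lifts to an element of $J^k_z$ of norm at most $\ell$. Thus, with a larger $C$,
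\begin{equation}\label{Compare}
\ell^{-C}d_0(y)\le|y|_z\le\ell^Cd_0(y)\quad\text{if }y\in\Wl(z),\ d_0(y)\le\ell^{-C}.
\end{equation}
So each functional $p\mapsto p(y)-p(\phi(z))$, $y\in W^s(z)$, has exponent at most $-\kappa$ under the dual cocycle. These functionals span a finite-dimensional space, and therefore
\begin{equation}\label{Decay}
|f^ny|_{T^nz}\le C(z)e^{-\kappa n/2}|y|_z .
\end{equation}
The conclusion of (3) holds for very large $n$. Suppose it holds for $n+1$, with $n\ge8m/\kappa$. Then $d_n(y)\le Ce^{-\kappa n/4}\le\ell(T^nz)^{-C}$, so $f^ny\in\Wl(T^nz)$. Now \eqref{Compare} and \eqref{Decay} give $d_n(y)\le e^{-\kappa n/4}$. This proves (3) by downward induction.

Finally, $\phi$ is uniformly smooth along $\exp\s\supset N_b$. This gives the first claim in (4). It also shows that the derivatives of order $k$ of $w\mapsto q_n\big(\phi((A^nw)T^n(vz))\big)$ are $O(\|q_n\|e^{-k\kappa n})$, locally uniformly. They tend to zero, so the limit is a polynomial.
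\end{proof}

Define the {\bf class} of $z$ by
\[[z]=\{vz:v\in V_b,\ \phi(vz)\in W^s(z)\}.\]
It is a union of $N_b$-orbits. Let $\cC_z$ be the space of functions on $[z]$ spanned by
\begin{equation}\label{Gen}
vz\longmapsto p\big(\phi(\exp(t_b(v)e)\,wz)\big),\qquad p\in\cP_z,\ e\in e_b+\fn_b,\ w\in N_b .
\end{equation}
These functions are constant on $N_b$-orbits. By Lemma \ref{Poly}(4) they depend polynomially on $(e,\log w)$, with bounded degree, so $\cC_z$ is finite-dimensional. It depends only on $b^+$ and on the class, and it is transported by $T$.

Let $|\cdot|_z$ be the norm on $\cC_z$ whose unit ball is the convex hull of the functions \eqref{Gen} with $|p|_z$, $|e-e_b|$ and $|w|$ at most $1$. By the polynomial dependence, $T$ changes this norm by a bounded factor.

\subsection{Conditional measures}
For a measurable partition $\zeta$ put $\zeta_n=T^{-n}\zeta$. Call $\zeta$ decreasing if $\zeta_1\le\zeta$, and then write $h(\zeta)=H(\zeta|\zeta_1)$.

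Fix a finite partition $\cR$ of $X$ into small sets with piecewise smooth boundaries. Let $\eta(z)$ consist of the points $vz$, $v\in V_b$, such that for all $n\ge0$ the element $A^nv$ is small and $T^n(vz)$, $T^nz$ lie over the same member of $\cR$. This is the standard subordinate partition. We have $\eta=\eta_1\vee\cR$, and $\eta_{-n}$ increases to the partition into points. The atoms are uniformly bounded and almost surely contain a neighborhood of $z$ in $V_bz$. Their conditional measures are Haar, and $h(\eta)=-\int\log|\det A_b|_{\fv_b}|\,d\beta$. Define $\eta^N$ in the same way from $N_b$. Then $h(\eta)-h(\eta^N)=\lambda$.

\begin{lemma}\label{Part}
There is a decreasing partition $\xi\ge\eta$ with $h(\xi)<\infty$ such that the following hold for almost every $z$. Here $\nu^n_z$ is the conditional measure on $\xi_n(z)$, and $\nu_z=\nu^0_z$.
\begin{enumerate}
\item $f^n\phi(\xi(z))\subset\Wl(T^nz)$ for large $n$. Conversely, for some $\eps(z)>0$, the atom $\xi(z)$ contains every $vz$, $v\in V_b$, with $|v|\le\eps(z)$, $\phi(vz)\in\Wl(z)$ and $d_0(\phi(vz))\le\eps(z)$.
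\item The conditional information satisfies $I(\xi|\xi_n\vee\eta)(z)=o(n)$.
\item The measure $\nu_z$ gives zero mass to every $N_b$-orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
We first realize the random system inside a diffeomorphism. Embed $X\times M$ in a sphere of large dimension. Each $\rho^\gamma\times\alpha^\gamma$, $\gamma\in S$, extends to a diffeomorphism of the sphere which is isotopic to the identity. Take a surface diffeomorphism having $S^\Z$ as a horseshoe, and a smooth skew product over it which equals these extensions over the rectangles of the horseshoe. The map $(\omega,x)\mapsto(\omega,x,\phi(x))$ identifies our system on $S^\Z\times X$ with an ergodic invariant measure of this diffeomorphism. Let $h$ be its entropy.

We apply the following facts from \cite[\S\S3.1--3.3 and Corollary 5.3]{LY} to the inverse diffeomorphism. There is a decreasing partition $\zeta$ subordinate to stable manifolds, with $h(\zeta)=h$. There is also a partition $\cQ$ of finite entropy, which may be taken to refine a given one, such that $\cQ^+=\bigvee_{n\ge0}\cQ_n$ and $\zeta^*=\zeta\vee\cQ^+$ satisfy
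\[h(\zeta^*)=h,\qquad\zeta^*=\zeta^*_1\vee\cQ^+ .\]
Take $\cQ$ to be a generator. Then $H(\cQ^+|\zeta^*_n)=nh=H(\cQ^+|\cQ^+_n)$. So $\cQ^+_{-n}$ and $\zeta^*$ are conditionally independent given $\cQ^+$. Letting $n\to\infty$, we obtain
\begin{equation}\label{Refine}\zeta\le\cQ^+.\end{equation}

Lift these partitions to $Z$ and put $\xi=\zeta\vee\eta$. Then $h(\xi)<\infty$, and (1) holds because $\zeta$ and $\eta$ are subordinate. Next,
\[I(\xi|\xi_n\vee\eta)=\sum_{j<n}I(\xi|\xi_1\vee\eta_{-j})\circ T^j .\]
The functions $I(\xi|\xi_1\vee\eta_{-j})$ tend to zero and have an integrable supremum. Maker's ergodic theorem gives (2).

Suppose (3) fails. By martingale convergence, $\nu^{-n}_z(N_bz)\to1$ on a set of positive measure. By ergodicity, $\nu_z(N_bz)=1$ almost everywhere. Thus $\zeta\vee\eta=\zeta\vee\eta^N$, and \eqref{Refine} gives $\cQ^+\vee\eta=\cQ^+\vee\eta^N$. However, the chain rule gives
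\[h(\cQ^+\vee\eta)=\lim\tfrac1nH\Big(\eta\vee\bigvee_{0\le j<n}\cQ_j\Big|\eta_n\Big)=h(\eta)+\lim\tfrac1nH\Big(\bigvee_{0\le j<n}\cQ_j\Big|\eta\Big).\]
The last limit is zero, since $H(\cQ_j|\eta)=H(\cQ|\eta_{-j})\to0$. The same computation applies to $\eta^N$. Hence $h(\eta)=h(\eta^N)$, a contradiction.
\end{proof}

By (1) and recurrence, $[z]=\bigcup_n\xi_n(z)$. Each atom of $\xi_n$ is, modulo null sets, a countable union of atoms of $\xi$. For two exhaustions of the classes with this property, the conditional measures are proportional on intersections of atoms. Hence the measure class of $\sum2^{-n}\nu^n_z$ is determined, for almost every $x$, by $m_X$ and the partition of $X$ into classes. In particular, for linked $b',b''$ in a conull set, $\rho^g$ carries the classes, the spaces $\cC_z$ and these measure classes over $b'$ to those over $b''$.

Elements of $\cC_z$ are bounded on atoms, by Lemma \ref{Poly}(2). Put $\|\psi\|_z=\|\psi\|_{L^2(\nu_z)}$, and let $\bar\cC_z$ be the image of $\cC_z$ in $L^2(\nu_z)$. The dimension of the image of $\cC_z$ in $L^2(\nu^n_z)$ is monotone in $n$ and equals $\dim\bar\cC_{T^nz}$. So it is almost surely a constant $k_0$. Thus a function with $\|\psi\|_z=0$ vanishes almost everywhere on the whole class.

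A function with $\|\psi\|_z\ne0$ vanishes only on a $\nu_z$-null set. To see this, put $s(z)=\max_{\|\psi\|_z=1}\nu_z\{\psi=0\}$, which is less than $1$ by compactness. If $s>0$ on a set of positive measure, martingale convergence gives $s(T^{-n}y)\to1$ on a set of positive measure. This contradicts recurrence. By compactness again,
\begin{equation}\label{SmallBall}
\sup_{\|\psi\|_z=1}\nu_z\{|\psi|\le\eps\}\to0\quad\text{as }\eps\to0 .
\end{equation}

\begin{lemma}\label{Good}
There are a set $\cG\subset Z$ of measure greater than $0.99$ and constants $C,c>0$ with the following properties.
\begin{enumerate}
\item $|\psi(z)|\le C\|\psi\|_z\le C^2|\psi|_z$ for $z\in\cG$ and $\psi\in\cC_z$.
\item For almost every $z$, if $\|\psi\|_z=1$ and $m\ge0$, then
\[\nu_z\{y\in\cG:|\psi(y)|\le e^{-m}\}\le Ce^{-cm}.\]
\item Let $Y\subset\cG$ lie in one class and in one segment $\{\exp(te_b)z:|t|\le2\}$. Suppose $\|\cdot\|_{y'}\le e^m\|\cdot\|_y$ for all $y,y'\in Y$. Then for every $\eps>0$ the set $Y$ meets at most $C_\eps e^{\eps m}$ atoms of $\xi$.
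\end{enumerate}
\end{lemma}
\begin{proof}
Each property will be arranged outside a set of measure less than $10^{-3}$. For (1) this is clear.

For (2), choose $\eps$, then $n_0$, then $C$, so that the following hold for all $\psi\in\bar\cC_z$ with $\|\psi\|_z=1$, on a set $K$ of measure greater than $1-10^{-4}$:
\[\nu_z\{|\psi|\le4\eps\}\le10^{-3},\qquad\|\psi-\psi(z)\|_{L^2(\nu^{-n_0}_z)}\le\eps,\qquad C^{-1}\le|\psi|_z\le C.\]
Here $|\cdot|_z$ is the quotient norm. This is possible by \eqref{SmallBall} and martingale convergence. By the maximal ergodic inequality, we may require that $\cG\subset K$ and that, for $y\in\cG$ and every $l$, at least half of the points $T^{-jn_0}y$, $0\le j<l$, lie in $K$.

Fix an atom and $\psi$ of norm one on it. Write $\|\psi\|_{j,y}$ for the norm in $L^2(\nu_y^{-jn_0})$. Let $E_j$ be the event that the first of the three conditions holds for the atom of $T^{-jn_0}y$ and that $\|\psi\|_{j+1,y}\le2\eps\|\psi\|_{j,y}$. It is measurable for $\xi_{-(j+1)n_0}$. On its atoms, Chebyshev's inequality puts three quarters of the mass in $\{|\psi|\le4\eps\|\psi\|_{j,y}\}$. So its conditional probability given $\xi_{-jn_0}$ is at most $2\cdot10^{-3}$. The probability that at least half of $E_0,\dots,E_{l-1}$ occur is therefore at most $2^l(2\cdot10^{-3})^{l/2}\le10^{-l}$.

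Now let $y\in\cG$ with $|\psi(y)|\le e^{-m}$. If $T^{-jn_0}y\in K$, then $\|\psi\|_{j,y}\ge C^{-j-1}$, because $T$ distorts the norms $|\cdot|_z$ boundedly. If also $j<l=\lfloor m/C'\rfloor$, with $C'$ large, then $|\psi(y)|\le\eps\|\psi\|_{j,y}$, and the second condition shows that $E_j$ occurs. This proves (2).

For (3), use Egorov's theorem to make the following uniform on $\cG$: the constant $m_0$ of Lemma \ref{Poly}(3), the contraction of $\fv_b$, the convergence in Lemma \ref{Part}(2), the size of the neighborhood contained in $\eta(z)$, and the convergence of the frequency of visits to a set of positive measure on which $\eps(\cdot)$ is bounded below. Let $y,y'\in Y$. Applying (1) to the functions \eqref{Gen} based at $y$, with $e=e_b$ and $w$ trivial, gives $|\phi(y')|_y\le Ce^m$. By Lemmas \ref{Poly}(3) and \ref{Part}(1), used at a return time of $y$, we get $y'\in\xi_n(y)$ for a fixed $n\le C(m+1)$. The set $Y$ meets boundedly many atoms of $\eta$. By Lemma \ref{Part}(2), an atom of $\xi_n\vee\eta$ contains at most $C_\eps e^{\eps n}$ atoms of $\xi$ that meet $\cG$.
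\end{proof}

\subsection{Comparing two pasts}
Choose measurably functions $\psi_1,\dots,\psi_{k_0}\in\cC_z$ which form an orthonormal basis of $\bar\cC_z$. Let $\Sigma_{z,r}\subset\R\times\R^{k_0}$ be the closed support of the image of $\sum2^{-n}\nu^n_z$ under
\[vz\longmapsto\big(t_b(v)/r,\ \psi_1(vz),\dots,\psi_{k_0}(vz)\big).\]
We give the closed subsets of $\R\times\R^{k_0}$ the compact Fell topology, and let $\GL(k_0,\R)$ act on the second factor.

\begin{lemma}\label{Leaf}
For almost every $z$, the map $v\mapsto\phi(vz)$ is $C^\infty$ on $V_b$.
\end{lemma}
\begin{proof}
The property is $T$-invariant, so suppose that it fails almost everywhere. Take a compact set $K\subset B\times[1,2]$ of positive measure such that:
\begin{itemize}
\item for $(b,r)\in K$ the fiber of $\cG$ over $b$ has measure greater than $0.9$, and all our almost sure statements hold for almost every $x$;
\item the function $x\mapsto\Sigma_{(b,x),r}$ depends continuously on $(b,r)\in K$, for convergence in measure.
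\end{itemize}

\noindent{\bf Step 1: bounded distortion.} Let $(b',r'),(b'',r'')\in K$ be linked by $g$. Choose independently and uniformly $x\in X$, $t\in[0,1]$, and $w',w''$ in the unit balls of $N_{b'},N_{b''}$. Put
\[y'=\big(b',\exp(tr'e_{b'})w'x\big),\qquad y''=\big(b'',\exp(tr''e_{b''})w''\rho^gx\big).\]
Both points lie in $\cG$ with probability at least $0.8$. The map $\rho^g$ sends $y'$ into the $N_{b''}$-orbit of $y''$. So almost surely it identifies $\bar\cC_{y'}$ with $\bar\cC_{y''}$, and the identification preserves the value at the base point. Let $R\ge1$ be the larger of the norms of this identification and of its inverse. Then
\begin{equation}\label{Related}
\Sigma_{y'',r''}=P\,\Sigma_{y',r'}\quad\text{for some $P\in\GL(k_0,\R)$ with }\|P^{\pm1}\|\le R .
\end{equation}
We claim that $R\le R_0$ with probability at least $1/2$, where $R_0$ is independent of the pair.

Consider the event that $y',y''\in\cG$, that $e^m\le R<e^{m+1}$, and that some nonzero $\psi$ has $\|\psi\|_{y''}\le e^{-m}\|\psi\|_{y'}$. Fix $x$ and $w''$. Then $y'$ ranges with Haar measure over a bounded box in a $V_{b'}$-orbit, and the conditional measures of Haar measure on the atoms of $\xi$ are the $\nu_{y'}$.

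Restrict $y'$ to one atom. Within the event, the corresponding points $y''$ lie in one class and on one segment, and their norms agree up to the factor $e^{2m+2}$. By Lemma \ref{Good}(3) they lie in at most $C_\eps e^{\eps m}$ atoms of $\xi$. For each of these atoms a single $\psi$ works, and it satisfies
\[|\psi(y')|=|\psi(y'')|\le Ce^{-m}\|\psi\|_{y'}.\]
By Lemma \ref{Good}(2), the event has conditional probability at most $C_\eps e^{\eps m-cm}$. The atoms that meet the box lie in a box of comparable volume. So the event has probability at most $Ce^{-cm/2}$. The same holds with the two points exchanged. Summing over $m$ proves the claim.

\noindent{\bf Step 2: homogeneity.} Take the pairs given by Lemma \ref{Pairs}. We may assume that they converge to $(b',r'),(b'',r'')\in K$. For each pair fix $t,w',w''$ so that $R\le R_0$ for at least half of the points $x$. By Lemma \ref{Mix}, the joint law of the $X$-coordinates of $y'$ and $y''$ tends to $m_X\times m_X$. Both marginals equal $m_X$. So, by the continuity on $K$, the joint law of the two sets in \eqref{Related} tends to the product of the laws of $\Sigma_{(b',\cdot),r'}$ and $\Sigma_{(b'',\cdot),r''}$. Condition \eqref{Related} with $R=R_0$ is closed, so it has probability at least $1/2$ for this product. By Fubini's theorem there is a set $E\subset\{b'\}\times X$, of positive $m_X$-measure, on which $\Sigma_{z,r'}$ lies in a single $\GL(k_0,\R)$-orbit.

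Write $b=b'$ and $r=r'$. For almost every $z\in E$ we have $\nu_z(E)>0$. For $\nu_z$-almost every $vz$, the set $\Sigma_{vz,r}$ is obtained from $\Sigma_{z,r}$ by translating the first factor by $-t_b(v)/r$ and applying a linear map to the second. By Lemma \ref{Part}(3), the stabilizer of $\Sigma_{z,r}$ in $\R\times\GL(k_0,\R)$ has uncountable projection to $\R$. This stabilizer is a Lie group, so it contains a one-parameter subgroup which projects onto $\R$. Hence $\Sigma_{z,r}$ contains the graph of a real analytic map $\R\to\R^{k_0}$.

\noindent{\bf Step 3: smoothness.} Every point of $\Sigma_{z,r}$ is a limit of the images of points $z_i=\exp(t_ie_b)z\in[z]$ at which all functions of seminorm zero vanish. The $t_i$ converge, and every element of $\cC_z$ is bounded along the $z_i$. By Lemma \ref{Poly}(3), all the $f^n\phi(z_i)$ lie in one closed disc $\Wl(T^nz)$. Since $\phi$ is continuous, the limit of the $z_i$ belongs to $[z]$. By Lemma \ref{Poly}(2), the elements of $\cC_z$ converge to their values at this limit.

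Applying this to the points of the analytic graph, we find that $[z]=V_bz$ and that every element of $\cC_z$ is an analytic function of $t_b(v)$. For $p\in\cP_z$, the function $p(\phi(\exp(te_b)wz))$ is a polynomial in $\log w$ with coefficients in $\cC_z$. So it is smooth on $V_b$. By Lemma \ref{Poly}(3), for $v$ in a bounded set and a suitable return time $n$, the points $f^n\phi(vz)$ lie in the part of $\Wl(T^nz)$ on which $\cP_{T^nz}$ provides coordinates. Hence $\phi(vz)$ is smooth in $v$. This contradicts our assumption.
\end{proof}

\subsection{Establishing smoothness}
\begin{proof}[Proof of Proposition \ref{Step}]
Give $\fv_b$ the Lyapunov norm $|v|_b^2=\sum_{n\ge0}e^{2\kappa n}|A^nv|^2$. It dominates the given norm, and $A_b$ contracts it by $e^{-\kappa}$. Put $\psi_z(v)=\phi(\exp(r_0v)z)$ for $|v|_b\le1$. Then $\psi_z=f^{-1}\circ\psi_{Tz}\circ A_b$.

Fix a large $k$. Since $\phi$ is uniformly continuous, we can choose $r_0$ so that every $\psi_z$ has oscillation at most the $\delta$ of Lemma \ref{Interp}(1). The function $m(z)=\|D^k\psi_z\|_{C^0}$ is almost surely finite by Lemma \ref{Leaf}, and $m(z)\le2^{-n}m(T^nz)+2C$. Recurrence gives $m\le2C$ almost everywhere. For almost every $b$ this holds for a dense set of $x$. By continuity of $\phi$, the map $\psi_{(b,x)}$ is then $C^{k-1}$ for every $x$, and it depends continuously on $x$ in the $C^{k-1}$ topology. As $k$ is arbitrary, $\fv_b\subset\s$.
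\end{proof}

\begin{proof}[Proof of Theorem \ref{Maps}]
By induction on $j$, we have $\g^s_b\subset\s$ almost surely. So the random walk has no negative exponent on $\g/\s$, and this holds for every $\theta$ with support $S$. Consider an irreducible subquotient of $\g/\s$. It is strongly irreducible, by Zariski connectedness. On it, $\log|\det|$ has nonnegative mean for every such $\theta$, and hence vanishes identically. So all exponents on it are zero. By Furstenberg's theorem \cite{Fu}, $\Gamma$ acts on it through a relatively compact group. Thus all eigenvalues on $\g/\s$ have modulus one, which means that $\fu\subset\s$. Now apply Lemma \ref{Subalg}.
\end{proof}

\section{Construction of a partially hyperbolic structure}\label{PH}

From now on $\phi$ is a homeomorphism. By Theorem \ref{Maps} the derivative $D\phi_x:\fu\to T_{\phi(x)}M$ is defined and continuous. Let $O$ be the open invariant set on which it is injective. A smooth injective map is an immersion somewhere, so $O\ne\emptyset$.

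Fix $\gamma\in\Gamma$. We now write $T=\rho^\gamma$, $A=A^\gamma$ and $f=\alpha^\gamma$. Let $\g=\g^s\oplus\g^c\oplus\g^u$ be the stable, neutral and unstable decomposition of $A$, with groups $G^s$, $G^c$, $G^u$, $G^{cs}$ and $G^{cu}$. Let $O_\gamma\supset O$ be the set on which $D\phi$ is injective on $\g^s$ and on $\g^u$. On it put $E^s=D\phi(\g^s)$ and $E^u=D\phi(\g^u)$.

\subsection{Splittings over compact sets}
\begin{lemma}\label{Split}
Let $Y\subset O_\gamma$ be compact with $T^{-1}Y\subset Y$. The vectors over $Y$ which do not grow exponentially under $Df^{-n}$ form a continuous complement $E^{cu}$ to $E^s$. If $TY=Y$, there is a continuous invariant splitting $E^s\oplus E^c\oplus E^u$ over $Y$, with $\|Df^n|_{E^c}\|\le C_\eps e^{\eps|n|}$ for all $\eps>0$.
\end{lemma}
\begin{proof}
Points forward asymptotic to $x$ lie in $G^sx$. So, by invariance of domain, a Pesin stable manifold of $f$ has dimension at most $\dim G^s$. Hence no invariant measure on $Y$ has a negative exponent on $TM/E^s$. By \cite{Sch}, $\|Df^{-n}\|\le C_\eps e^{\eps n}$ on this quotient.

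Let $\Pi$ be the orthogonal projection to $E^s$. The map $Df\,\Pi\,Df^{-1}-\Pi$ vanishes on $E^s$ and takes values in $E^s$. So the projections $Df^n\,\Pi\,Df^{-n}$ converge exponentially, and $E^{cu}$ is the kernel of their limit. For invariant $Y$, define $E^{cs}$ symmetrically and put $E^c=E^{cs}\cap E^{cu}$.
\end{proof}

For small $g\in G$ put $w_g(x)=\phi(gx)-\phi(x)\in\R^D$. Its component normal to $M$ is $O(|w_g|^2)$, and will be absorbed in the error terms.

\begin{lemma}\label{Secant}
Let $Y\subset O_\gamma$ be compact and invariant. The following hold uniformly for $x\in Y$.
\begin{enumerate}
\item For small $g\in G^{cs}$, the distance from $w_g(x)$ to $E^{cs}$ is $O(|w_g(x)|^{3/2})$. The same holds with $cu$ or $c$ in place of $cs$.
\item Every unit vector in $E^c$ at $\phi(x)$ is a limit of vectors $w_g(x)/|w_g(x)|$, with $g\in G^c$ tending to the identity.
\item Let $s\in G^s$ be bounded, with $sx\in Y$. There is an isomorphism $H_{x,s}$ between the fibers of $E^c$ at $\phi(x)$ and $\phi(sx)$, bounded together with its inverse, such that for small $g\in G^c$
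\[w_g(sx)=H_{x,s}w^c_g(x)+O(|w_g(x)|^{3/2}).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w_j=w_{A^jg}(T^jx)$, so that $w_{j+1}=Df\,w_j+O(|w_j|^2)$. As long as the $w_j$ stay small, so do the elements $A^jg$, by induction and the continuity of $\phi^{-1}$.

(1) Use adapted norms. While $|w_j|\le\delta_0$, for a small fixed $\delta_0$, the condition $|w_j^u|\ge|w_j^{cs}|^{3/2}$ is preserved and forces $|w_j^u|$ to grow at a definite exponential rate. Suppose that this condition holds for $j=0$ and for arbitrarily small nontrivial $g\in G^{cs}$. Iterate until the first time at which $|w_j|\ge\delta_0$, and pass to a limit. We obtain a nontrivial $g'\in G^{cs}$ such that $A^{-j}g'$ tends to the identity. This is impossible.

(2) Let $e\in E^c$ be a unit vector. Write the point $\exp_{\phi(x)}(\delta e)$ as $\phi(sugx)$, with small $s\in G^s$, $u\in G^u$ and $g\in G^c$. Then
\[\delta e+O(\delta^2)=w_g(x)+D\phi_x(\log s+\log u)+o(|s|+|u|).\]
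Projecting to $E^s\oplus E^u$ and using (1), we get $w_g(x)=\delta e+o(\delta)$.

(3) Let $w'_j$ be the corresponding vectors for $sx$. Put $\delta=\max(|w_0|,|w_0'|)$ and $n=\lceil K\log(1/\delta)\rceil$, with $K$ large and fixed. Denote by bars the classes in $Q=TM/(E^s\oplus E^u)\cong E^c$. By (1), $|w_j|$ is comparable to $|\bar w_j|$. Lemma \ref{Split} and induction then give, for small $\eps$,
\begin{equation}\label{Slow}
|w_j|\le Ce^{\eps j}\delta\quad(j\le n),\qquad Df^{-n}\bar w_n=\bar w_0+O(\delta^{3/2}),
\end{equation}
and likewise for $w'_j$.

Since $\phi$ is uniformly smooth along $U$, the bundle $Q$ is Lipschitz along $G^s$-orbits. Let $I_j$ be the identification of its fibers at time $j$ by orthogonal projection. Then $Df^{-j}I_jDf^j$ converges exponentially to an isomorphism $H_{x,s}$. Also $|w_n-w_n'|$ is exponentially small in $n$, because $gsx=(gsg^{-1})gx$ and $G^c$ normalizes $G^s$. For large $K$ this gives $|I_n\bar w_n-\bar w_n'|\le\delta^2$. Therefore $\bar w_0'=H_{x,s}\bar w_0+O(\delta^{3/2})$, which proves (3).
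\end{proof}

\subsection{Nondegeneracy along stable subgroups}
\begin{proposition}\label{Immersion}
$O=X$.
\end{proposition}
\begin{proof}
By Lemma \ref{GroupU} it suffices to show that $O$ is $G^s$-invariant, since $\gamma$ is arbitrary. Fix $x_0\in O$. Let $U_\gamma$ be the normal subgroup generated by $G^s$ and $G^u$. Its orbit closures are the fibers of a nilmanifold factor of $X$. On this factor all eigenvalues of $T$ have modulus one, so $T$ is distal there. Let $X_0$ be the preimage of the minimal set through the image of $x_0$.

\noindent{\bf Step 1: orbits which stay in $O$.} For every $y\in X_0$ the set $\bigcup_nT^nG^sy$ is dense in $X_0$. Indeed, the closure of $G^sy$ is a closed orbit of a connected group with Lie algebra $\fh\supset\g^s$. Volumes of closed orbits are bounded below, and $|\det A|=1$. So $\fh$ projects onto $\g^u$, since otherwise the volume of the $T^n$-image would tend to zero. Every limit of $A^n\fh$ then contains both $\g^s$ and $\g^u$. Thus the closure of our set contains a $U_\gamma$-orbit, and equals $X_0$.

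In particular every $G^s$-orbit in $X_0$ meets $O$. By compactness there are $R,r>0$ and a compact set $O_1\subset O$ such that every $G^s$-ball of radius $R$ in $X_0$ contains a $G^s$-ball of radius $r$ lying in $O_1$. A fixed power of $T^{-1}$ expands $r$-balls over $R$-balls. Taking nested balls, we obtain the following.

\smallskip
\noindent$(*)$ For each $\delta>0$ there is a compact set $Y_\delta\subset O\cap X_0$, with $T^{-1}Y_\delta\subset Y_\delta$, which is $\delta$-dense in every $G^s$-orbit of $X_0$.
\smallskip

Fix a nonempty compact invariant set $Y\subset O\cap X_0$. Call a point of $G^sY$ {\em regular} if its backward orbit is relatively compact in $O$. Its whole orbit then is, so Lemmas \ref{Split} and \ref{Secant} apply to it. By $(*)$, regular points are dense in each orbit $G^sp$, $p\in Y$.

\noindent{\bf Step 2: $E^c$ extends smoothly along $G^sp$ near $p$.} Let $B\subset\g^s$ be a ball for an adapted norm, so small that $\exp(B)Y$ is relatively compact in $O$. Fix $p\in Y$ and a small $g\in G^c$. Put $\delta_g=|w_g(p)|$ and
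\[\psi_j(v)=w_{A^jg}\big(\exp(v)T^jp\big),\qquad v\in B,\quad 0\le j\le n=\lceil2\log(1/\delta_g)\rceil .\]
These maps are bounded in every $C^k$ norm. They satisfy $\psi_j=\Phi_j\cdot(\psi_{j+1}\circ A)$, where $\Phi_j$ is the average of $D(f^{-1})$ over a straight segment. The $\Phi_j$ are also bounded in every $C^k$ norm.

Given a large $k$, take the dense subsets required in Lemma \ref{Interp}(2) from $(*)$. The orbits of all these points lie in one compact invariant subset of $O$. So Lemma \ref{Secant}(3) and \eqref{Slow} allow us to take $\mu_j=Ce^{\eps j}\delta_g$. Lemma \ref{Interp}(2) gives
\[\|\psi_0\|_{C^k}\le C_k(\delta_g+2^{-n})\le C_k'\delta_g .\]
By Lemma \ref{Secant}(2), every unit vector $e\in E^c$ at $\phi(p)$ is the value at $v=0$ of a $C^\infty$ limit of maps $\psi_0/\delta_g$. At a regular point $sp$, this limit equals $H_{p,s}e\in E^c$. Hence $E^c$, which is defined at the regular points, extends to a smooth bundle over a neighborhood of $p$ in $G^sp$. The size of the neighborhood and the bounds are uniform in $p$.

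\noindent{\bf Step 3: a bounded dual form.} Fix a basis of $\g^s$. At a regular point, let $\Omega$ be the form of degree $\dim\g^s$ which has kernel $E^{cu}$ and takes the value $1$ on the $D\phi$-image of this basis. It satisfies
\begin{equation}\label{Eigen}
f^*\Omega(Ty)=\det(A|_{\g^s})\,\Omega(y).
\end{equation}
By Step 2 it extends smoothly to a uniform neighborhood of $p$ in $G^sp$. By \eqref{Eigen} it extends smoothly to all of $G^sp$, with the same normalization.

For $x\in G^sp$ put $\psi_j(v)=\Omega(\exp(v)T^jx)$, with $v$ in a fixed small ball. The $C^k$ norms of $\psi_j$ are bounded as $j\to\infty$, and \eqref{Eigen} is an equation of the type in Lemma \ref{Interp}(2). By $(*)$ and Lemma \ref{Split}, we may take $\mu_j$ to be a constant independent of $x$ and $j$. Therefore $|\Omega(x)|\le C$.

So the Jacobian of $D\phi|_{\g^s}$ is bounded below on $G^sY$, which is dense in $X_0$. By continuity it is bounded below on $X_0$. The same argument for $T^{-1}$ shows that $X_0\subset O_\gamma$.

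We can now apply Lemma \ref{Secant} to $X_0$ itself. For $v\in\g^c\cap\fu$ and $s\in G^s$ it gives $D\phi_{x_0}v\in E^c$ and $D\phi_{sx_0}v=H_{x_0,s}D\phi_{x_0}v$. Since $\fu=\g^s\oplus(\g^c\cap\fu)\oplus\g^u$, we conclude that $sx_0\in O$.
\end{proof}

\subsection{Holonomies}
Lemmas \ref{Split} and \ref{Secant} now hold with $Y=X$. By Lemma \ref{Secant}(1), the $\phi$-image of a small $G^{cs}$-plaque projects injectively to $E^{cs}$. By invariance of domain it is a graph over an open set. By the same lemma, this graph is $C^1$ and tangent to $E^{cs}$. The same holds for $G^{cu}$ and $G^c$. So $f$ is dynamically coherent, with center leaves $W^c(x)=\phi(G^cx)$.

The center has subexponential growth, so normal hyperbolicity and bunching hold to all orders. We use the standard consequences \cite[Theorems 3.5 and 6.1]{HPS}; see also \cite[Theorem B]{PSW}. The center, center-stable and center-unstable leaves are uniformly $C^\infty$. The stable and unstable holonomies between center leaves, over bounded distances, are uniformly $C^\infty$. In our setting these holonomies are
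\[\mathrm{hol}_s:\phi(gx)\mapsto\phi(gsx),\qquad g\in G^c,\quad s\in G^s\cup G^u .\]

For $x,y\in X$ define a local homeomorphism of $M$ by
\[\tau_{x,y}:\phi(gx)\mapsto\phi(gy),\]
where $g$ ranges over a fixed small ball in $G$.

\begin{proposition}\label{Holonomy}
If $y\in U_Rx$, then $\tau_{x,y}$ is smooth, and $\|\tau_{x,y}\|_{C^k}\le C_{k,\eps}R^\eps$ for all $k$ and all $\eps>0$.
\end{proposition}
\begin{proof}
The germ of $\tau_{x,y}$ at $\phi(gx)$ is that of $\tau_{gx,gy}$, and $gy\in U_{CR}gx$. So it suffices to estimate jets at $\phi(x)$. By Lemma \ref{GroupU} we may assume $y=sx$, with $s\in G^s$ and $|s|\le R^C$. We have $\mathrm{hol}_s=f^{-n}\circ\mathrm{hol}_{A^ns}\circ f^n$, and $A^ns$ is bounded for some $n\le C\log R$. By the chain rule, the jets of order $k$ of $f^{\pm n}$ along center leaves are at most $C_{k,\eps}e^{\eps n}$. This proves the estimate for $\mathrm{hol}_s$.

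Now define $\Psi_x(\phi(gx),u,s')=\phi(gus'x)$, for small $g\in G^c$, $u\in G^u$ and $s'\in G^s$. In the first variable this is a composition of two holonomies over bounded distances. In the other two it is uniformly smooth by Theorem \ref{Maps}. Uniform separate smoothness implies joint smoothness, with uniform bounds. The derivative at the center is uniformly invertible, by Proposition \ref{Immersion}. So the $\Psi_x$ are uniform smooth charts of $M$. In them,
\[\Psi_{sx}^{-1}\circ\tau_{x,sx}\circ\Psi_x=\mathrm{hol}_s\times\mathrm{id}.\qedhere\]
\end{proof}

\section{Conclusion of the proof}\label{Conc}

Put $\delta(x,g)=d(\phi(x),\phi(gx))$. Proposition \ref{Holonomy} gives, for small $g$,
\begin{equation}\label{Transport}
\delta(y,g)\le C_\eps R^\eps\delta(x,g)\qquad(y\in U_Rx).
\end{equation}
Call a small element $g$ an {\bf $R$-return} of $x$ if $gx\in U_Rx$. Since $U$ is normal, $g^{\pm1}$ is then a $CR$-return of every point of $U_Rx$. Moreover, a product of $j$ such returns, with bounded partial products, is a $CjR$-return.

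\begin{lemma}\label{Holder}
The map $\phi$ is $\frac12$-H\"older.
\end{lemma}
\begin{proof}
Fix $x\in X$ and a small $r>0$. By Lemma \ref{GroupU}, the set $U_Rx$ is $r^2$-dense for $R=r^{-K}$, with $K$ fixed. Below, $\eps$ denotes an arbitrarily small constant which may change from line to line. All estimates are uniform in $x$.

First let $g$ be a $2R$-return of a point $x_1$, with $|g|\ge r^2$. Choose $j$ comparable to $1/|g|$ so that $g^j$ has a fixed small size. By the continuity of $\phi^{-1}$ and \eqref{Transport},
\[c\le\delta(x_1,g^j)\le\sum_{i<j}\delta(g^ix_1,g)\le jr^{-\eps}\delta(x_1,g).\]
Hence
\begin{equation}\label{Lower}|g|\le r^{-\eps}\delta(x_1,g).\end{equation}

The set $U_Rx$ contains at least $cr^{-2d}$ points which are $r^2$-separated. Since $\dim M=d$, some ball of radius $r/2$ in $M$ contains the images of at least $cr^{-d}$ of them. Fix one of these points, $x_1$, and write the others as $gx_1$. Then $\delta(x_1,g)\le r$, and \eqref{Lower} gives $|g|\le r^{1-\eps}$.

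The vectors $\log g$ are $cr^2$-separated, lie in a ball of radius $r^{1-\eps}$, and number at least $cr^{-d}$. By volume, they cannot all lie within $r^{1+d\eps}$ of a hyperplane. So we can choose $g_1,\dots,g_d$ among these elements such that every $v\in\g$ has the form
\[v=\sum a_i\log g_i,\qquad|a_i|\le|v|r^{-1-\eps}.\]

Let $|g|=r^{3/4}$, apply this to $v=\log g$, and put $g'=\prod g_i^{\lfloor a_i\rfloor}$. This product has at most $r^{-1/4-\eps}$ factors. By the Baker--Campbell--Hausdorff formula, $d(g,g')\le r^{1-\eps}$. Its partial products move $x$ within $U_{R^C}x_1$, so \eqref{Transport} gives $\delta(x,g')\le r^{3/4-\eps}$.

Thus, whenever $d(x,y)=t$ is small, there is $x'$ with $d(x',y)\le t^{5/4}$ and $d(\phi(x),\phi(x'))\le t^{1/2}$. Iterating this and using the continuity of $\phi$, we get $d(\phi(x),\phi(y))\le Ct^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
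Let $x,y\in X$. By Lemma \ref{GroupU} there are points $y_j\in U_{R_j}x$ with $R_j\le C^j$ and $d(y_j,y)\le2^{-j}$. By Lemma \ref{Holder}, $\tau_{x,y_j}\to\tau_{x,y}$ uniformly, with error $O(2^{-j/2})$. By Proposition \ref{Holonomy}, $\|\tau_{x,y_j}\|_{C^k}\le C_{k,\eps}e^{\eps j}$ for all $k$ and $\eps$. Interpolation gives convergence in every $C^k$ norm on a smaller domain. So every $\tau_{x,y}$ is smooth near $\phi(x)$.

Lift $\phi$ to a homeomorphism $\tilde\phi:G\to\tilde M$, and use it to transport the action of $G$ on itself by right translations. Locally, each map of the resulting action is some $\tau_{x,y}$. We thus have a continuous action of a Lie group on $\tilde M$ by $C^\infty$ diffeomorphisms. Such an action is jointly $C^\infty$ \cite[\S5.2]{MZ}. Its orbit map $\tilde\phi$ is therefore smooth and has constant rank. Being bijective, it is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Anosov}]
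By the theorem of Franks and Manning \cite{F,M}, in the form recalled in \cite{FKS}, we may conjugate $\alpha$ topologically so that $\gamma_0$ acts by a hyperbolic affine map. Let $\langle\gamma_0\rangle=\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma$ be a subnormal chain. If $\Gamma_i$ acts affinely, then every element of $\Gamma_{i+1}$ conjugates $\gamma_0$ to an affine map. By Walters' theorem \cite{W}, it is itself affine. Hence $\Gamma$ acts affinely, and Theorem \ref{Main} applies.
\end{proof}

\appendix
\section{A heat kernel bound on orbits of characters}\label{Heat}

We keep the assumptions of Section \ref{Prelim}. Let $\theta$ be a probability measure whose support $S$ is a finite symmetric generating set containing the identity.

\begin{theorem}\label{HeatThm}
For every nonzero $\chi\in H^1(X;\Z)$ there is $C$ such that
\[\theta^{*n}\{\gamma:\gamma\chi=\chi'\}\le C/n\qquad\text{for all $\chi'$ and all }n\ge1 .\]
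\end{theorem}

\begin{lemma}\label{Iso}
Every finite set $Y\subset\Gamma\chi$ satisfies $\sum_{s\in S}|sY\triangle Y|\ge c|Y|^{1/2}$.
\end{lemma}
\begin{proof}
Replace $\Gamma$ by its image in $\GL(W)$, where $W$ is the rational span of $\Gamma\chi$. This image is Zariski connected and is not virtually cyclic. It suffices to prove the inequality with any finite subset of $\Gamma$ in place of $S$.

\noindent{\bf Case 1: $\Gamma$ is not solvable.} Some term $\Delta$ of its derived series has a nontrivial perfect connected Zariski closure. Let $W^\Delta\ne W$ be the space of $\Delta$-fixed vectors. Since the closure is perfect and connected, $W/W^\Delta$ has no nonzero invariant subspace on which $\Delta$ is virtually abelian. By the theorem of Bekka and Guivarc'h \cite[Theorem 1]{BG}, $\Delta$ has a spectral gap on $\ell^2$ of the nonzero lattice points of $W/W^\Delta$. The orbit $\Gamma\chi$ projects into this set. Apply the gap to the square root of the push-forward of $1_Y$. This gives the inequality, even with $|Y|$ in place of $|Y|^{1/2}$.

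\noindent{\bf Case 2: $\Gamma$ is solvable.} We use the following observation. Let $\Delta'\lhd\Delta$ be finitely generated groups, and suppose that a $\Delta$-orbit splits into infinitely many infinite $\Delta'$-orbits. Then the inequality holds on this orbit, with generators of the two groups. Indeed, suppose that $Y$ meets $k$ of the $\Delta'$-orbits, and that its largest intersection with one of them has size $l$. Each of the $k$ orbits contributes a boundary point. Along a simple path in the graph of $\Delta'$-orbits, the size of the intersection drops from $l$ to $0$, which contributes at least $l$ boundary points. Finally, $\max(k,l)\ge|Y|^{1/2}$.

By the Lie--Kolchin theorem, $N=[\Gamma,\Gamma]$ is a unipotent group of integer matrices. So it is finitely generated and torsion-free. If $N$ fixes $\chi$, it is trivial. Then $\Gamma$ is abelian of rank at least two and acts freely on $\Gamma\chi$, so the observation applies. Otherwise all $N$-orbits in $\Gamma\chi$ are infinite. If there are infinitely many of them, the observation applies again.

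If there are finitely many, it suffices to treat each one. Take a central series of $N$ with infinite cyclic quotients, and let $N'$ be its smallest term that acts nontrivially on the given $N$-orbit. The $N'$-orbits there are infinite orbits of a cyclic unipotent group. We claim that there are infinitely many, so that the observation applies to $N'\lhd N$. If not, $\Gamma\chi$ is a finite union of orbits of cyclic unipotent groups. Its Zariski closure is irreducible, so it is a single orbit of a one-parameter unipotent group, isomorphic to the affine line. The group $\Gamma$ acts faithfully on this line and preserves an infinite closed discrete set of real points. Hence $\Gamma$ is virtually cyclic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HeatThm}]
This is Nash's argument. For a function $F$ on $\Gamma\chi$ write $\|\nabla F\|_p=\sum_{s\in S}\|sF-F\|_p$. Lemma \ref{Iso} and the coarea formula give $\|F\|_2\le C\|\nabla F\|_1$. Applying this to $F^2$ and using H\"older's inequality, we get $\|F\|_2^2\le C\|F\|_1\|\nabla F\|_2$.

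The Markov operator $P$ of $\theta$ preserves counting measure. Since $S$ contains the identity, $\|F\|_2^2-\|PF\|_2^2\ge c\|\nabla F\|_2^2$. So for a point mass $F$, the numbers $u_n=\|P^nF\|_2^2$ satisfy $u_n-u_{n+1}\ge cu_n^2$. Hence $u_n\le C/n$. The same holds for the adjoint of $P$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\end{document}
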